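\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Global well-posedness of the 2D stochastic NLS]
{Global well-posedness of two-dimensional stochastic nonlinear Schr\"odinger equations at the regularity of the Gibbs measure}
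\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Wick ordered defocusing nonlinear Schr\"odinger equation of arbitrary odd degree on the two-dimensional torus, without damping and with the additive forcing $\jb{\nabla}^{-1}\xi$, where $\xi$ is a space-time white noise. Its solutions have infinite mass and energy at every positive time. For every initial datum in $H^1$, with or without an added Gaussian free field, we prove that the Galerkin approximations converge on all bounded time intervals. The limit is the unique solution in a class defined by bounds on one-time distributions. It grows at most polynomially and satisfies a free energy inequality.

The a priori bound comes from a hypercontractive estimate for the law of the solution, with an exponent that increases with the temperature. Convergence and uniqueness follow from an $L^2$ difference estimate in which the potential is averaged over short time intervals.
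\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
This paper concerns the initial value problem for the renormalized stochastic nonlinear Schr\"odinger equation (SNLS)
\begin{equation}\label{SNLS}
\begin{cases}
i\partial_t u=(1-\Delta)u+\wick{|u|^{2m-2}u}+i\jb{\nabla}^{-1}\xi,\\
u(0)=u_0+\theta_0^{1/2}\phi,
\end{cases}
\end{equation}
on $\T^2=(\R/2\pi\Z)^2$. Here $m\ge2$ is an integer, $\xi$ is a complex space-time white noise, $\phi$ is an independent Gaussian free field, $u_0\in H^1(\T^2)$, and $\theta_0\ge0$. The choice $\theta_0=0$ gives deterministic data. The forcing has the spatial covariance of the free field, so solutions lie just outside $L^2(\T^2)$. We construct them for all times.

For smoother noise, \eqref{SNLS} can be handled with deterministic estimates and It\^o's formula for the conserved quantities; see de Bouard and Debussche \cite{dBD} on $\R^d$ and Cheung and Mosincat \cite{CM} on tori. Cheung, Li and Oh \cite{CLO} went below the energy space for the cubic equation on $\R^3$ by the $I$-method, and Forlano, Oh and Wang \cite{FOW} obtained local solutions on $\T$ with almost space-time white noise. These arguments work in subcritical spaces. The critical Sobolev index of \eqref{SNLS} is $1-\frac1{m-1}$, so our solutions are supercritical for every $m$, by nearly a full derivative when $m$ is large.

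Without forcing, the same regularity is that of the Gibbs measure. Bourgain \cite{Bo96} constructed global solutions with Gibbs data for $m=2$. For general $m$, Oh and Thomann \cite{OT} obtained solutions by compactness, and Deng, Nahmod and Yue \cite{DNY1} obtained strong solutions by introducing random averaging operators. In each case the control for large times comes from the invariance of the measure, as in \cite{Bo94}.

The forcing in \eqref{SNLS} heats the system at a constant rate, and invariance is lost. Two ways around this difficulty are known for other equations. Gubinelli, Koch, Oh and Tolomeo \cite{GKOT} globalized the cubic stochastic wave equation on $\T^2$ by an $I$-method for the difference between the solution and the stochastic convolution. Oh, Quastel and Sosoe \cite{OQS} treated the stochastic KdV equation with white noise data, using that the law at time $t$ is exactly a white noise of variance $1+t$. The first argument uses the low degree of the nonlinearity and the smoothing of the wave propagator. The second uses an explicit family of laws. Neither feature is available for \eqref{SNLS}. To our knowledge, global well-posedness of \eqref{SNLS} has not been proved for any $m\ge2$, even for zero initial data.

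\subsection{Main result}
We give $\T^2$ its normalized Lebesgue measure and set $\Lambda=1-\Delta$, $S(t)=e^{-it\Lambda}$ and $\jb n^2=1+|n|^2$. Let $g_n$, $n\in\Z^2$, be standard complex Gaussians and let $\beta_n$ be complex Brownian motions with $\E|\beta_n(t)|^2=t$, all independent. Put
\[
\phi=\sum_n\frac{g_n}{\jb n}e^{in\cdot x},\qquad
Z(t)=\sum_n\frac{\beta_n(t)}{\jb n}e^{in\cdot x},\qquad
\mu_\theta=\Law(\theta^{1/2}\phi).
\]
We view $\mu_\theta$ as a measure on $H^{-1}$. The solution of the linear problem is
\[
z(t)=S(t)u(0)+\int_0^tS(t-s)\,dZ(s).
\]
Its random part has law $\mu_{\theta(t)}$, where $\theta(t)=\theta_0+t$ plays the role of a temperature.

As in \cite{GKO}, the renormalization depends on time. Define the complex Hermite polynomials by
\[
e^{x\zeta+y\bar\zeta-\sigma xy}=\sum_{j,k\ge0}\frac{x^jy^k}{j!\,k!}H_{j,k}(\zeta;\sigma).
\]
For real $N\ge2$, let $\Pi_N$ be the projection onto frequencies $|n|\le N$, let $\sigma_N=\sum_{|n|\le N}\jb n^{-2}\sim\log N$, and set
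\[
F_N(\theta,v)=H_{m,m-1}(\Pi_Nv;\theta\sigma_N),\qquad
V_N(\theta,v)=\frac1m\int_{\T^2}H_{m,m}(\Pi_Nv;\theta\sigma_N)\,dx .
\]
Let $F_\infty$ and $V_\infty$ be the limits along dyadic $N$, in $H^{-1}$ and $\R$ respectively. They exist $\mu_\theta$-almost everywhere by Lemma \ref{LEM:size}, and we set them equal to zero elsewhere. The nonlinearity in \eqref{SNLS} is $F_\infty(\theta(t),u(t))$. We write $\Pi_\infty=\mathrm{Id}$.

A \emph{solution at level} $N\in[2,\infty]$ is a process with paths in $C([0,\infty);H^{-1})$ such that, almost surely,
\begin{equation}\label{mild}
u(t)=\Pi_Nz(t)-i\int_0^tS(t-s)\Pi_NF_N(\theta(s),u(s))\,ds\qquad(t\ge0),
\end{equation}
with the integrand in $L^1_{\rm loc}H^{-1}$. For finite $N$ this is a finite-dimensional SDE. It\^o's formula gives $d\|u\|_{L^2}^2=\sigma_N\,dt+2\re\jb{u,dZ}$, so it has a unique global solution $u_N$, with finite moments of all orders.

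\begin{definition}\label{DEF:reg}
Let $G$ be an event, $T\ge1$ and $R\ge\theta(T)$. A solution $u$ at level $N$ is \emph{$(T,R)$-controlled on $G$} if
\begin{equation}\label{control}
\PP\big(G\cap\{u(t)\in B\}\big)\le R\,\mu_{\theta(t)}(\Pi_N^{-1}B)^{\theta(t)/R}
\end{equation}
for all $0<t\le T$ and all Borel sets $B\subset H^{-1}$. A \emph{regular solution} of \eqref{SNLS} is a solution at level $\infty$ which, for every $T\ge1$ and $\eps>0$, is $(T,R)$-controlled for some $R$ on an event of probability at least $1-\eps$.
\end{definition}

Condition \eqref{control} becomes weaker as $R$ increases. It follows, for instance, from a uniform $L^{1+c\theta(t)}(\mu_{\theta(t)})$ bound on the density of $u(t)$, and it is an analogue of the compressibility condition for regular Lagrangian flows. We write $\Ent(\nu|\mu)$ for relative entropy.

\begin{theorem}\label{THM:main}
Let $m\ge2$, $u_0\in H^1(\T^2)$ and $\theta_0\ge0$.
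\begin{enumerate}
\item[(i)] There is an adapted process $u$ such that $u_N\to u$ in probability in $C([0,T];H^{-\eps}(\T^2))$ for all $T,\eps>0$.
\item[(ii)] The process $u$ is a regular solution of \eqref{SNLS}. Every regular solution with the same data and noise is indistinguishable from $u$.
\item[(iii)] For every $t>0$, we have $\Law(u(t))\ll\mu_{\theta(t)}$ and
\begin{equation}\label{free}
\theta(t)\Ent\big(\Law(u(t))\,\big|\,\mu_{\theta(t)}\big)+\E\big[V_\infty(\theta(t),u(t))\big]
\le\|u_0\|_{H^1}^2+\frac1m\|u_0\|_{L^{2m}}^{2m},
\end{equation}
both terms on the left being finite.
\item[(iv)] There is $A=A(m)$ such that, almost surely, $\sup_{t\ge0}\jb t^{-A}\|u(t)\|_{H^{-\eps}}<\infty$ for every $\eps>0$.
\end{enumerate}
\end{theorem}

\subsection{Overview of the proof}
The proof has two independent parts. One shows that the $u_N$ are controlled uniformly in $N$. The other shows that any two controlled solutions at high levels are close.

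For the first part, we measure the density of $u_N(t)$ with respect to $\mu_{\theta(t)}$ in $L^p$, where
\[
p=1+\theta(t)/K
\]
and $K$ is large. Nelson's hypercontractivity theorem says exactly that the noise does not increase this norm. The Hamiltonian flow preserves it after we insert the weight $\exp(-\int\frac{Q\,dt}{K+\theta})$, where $Q$ is the derivative of $\|u\|_{H^1}^2$ along the flow. By conservation of energy and Wick ordering, $-\int Q\,dt$ is the increment of $V_N$ up to a martingale. The size of that martingale is governed by $\|F_N\|_{H^{-1}}$, which is essentially bounded by the power $1-\frac1{2m}$ of $V_N$. This gain closes a stopping time argument.

Weights given by a time integral of $Q$ are familiar from the theory of quasi-invariant Gaussian measures begun by Tzvetkov \cite{Tz}; see Debussche and Tsutsumi \cite{DT}. To pass from bounds on the density to bounds on trajectories we use Bourgain's argument \cite{Bo94}, in the quasi-invariant form due to Forlano and Tolomeo \cite{FT}.

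For the second part, let $w$ be the difference of two solutions, projected to frequencies at most $M$. The linearized nonlinearity is
\[
mH_{m-1,m-1}\,w+(m-1)H_{m,m-2}\,\bar w .
\]
The first coefficient is real and does not change $\|w\|_{L^2}$. The second has supremum of size $(\log M)^{2m-2}$, which is too large for Gronwall's inequality. We show that, after averaging along the linear flow over a time $\exp(-(\log M)^{1/2m})$, it acts with norm $O(\log M)$. Property \eqref{control} makes this Gaussian estimate available at the start of each short interval. A similar transfer of short-time estimates through density bounds is used in \cite{FT}.

A growth rate $O(\log M)$ costs a small power of $M$ on a short interval independent of $M$. We then replace $M$ by $M^{1/2}$ and repeat. This last device is a form of Yudovich's argument \cite{Yu}, and iterations of the same type appear in \cite{Bo00,BS}.

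\subsection{Further remarks}

\begin{remark}
No ansatz for the solution is used. The difference estimate relies only on \eqref{mild} and \eqref{control}, and the uniqueness in Theorem \ref{THM:main} does not require adaptedness. We make no claim about solutions that are not regular.
\end{remark}

\begin{remark}
When $\theta_0=0$, the exponent $p$ tends to $1$ as $t\to0$, at the rate that keeps the norm of the shifted Gaussian density equal to $\exp(\|u_0\|_{H^1}^2/K)$. This is why deterministic data need no separate local theory.
\end{remark}

\begin{remark}
The a priori bound uses that the covariance of the noise is the inverse of the quadratic part of the energy. It does not cover $\jb\nabla^{-s}\xi$ with $s\ne1$. The square torus is used for lattice point counting and for the Strichartz estimate \eqref{Str}, whose loss must be logarithmic.
\end{remark}

\subsection{Structure of the paper}
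Section \ref{SEC:pre} collects counting and Gaussian estimates. Section \ref{SEC:stab} proves the difference estimate. Section \ref{SEC:apriori} proves that the Galerkin solutions are uniformly controlled. Section \ref{SEC:conv} combines the two and proves Theorem \ref{THM:main}.

\section{Preliminaries}\label{SEC:pre}

\subsection{Notation}
We write $\jb{f,g}=\int f\bar g\,dx$, and $E_N$ for the range of $\Pi_N$. Given a frequency scale $M\ge2$, we put $\ell=\log M$. Constants $c,C$ and those implicit in $\les$ may depend on $m$, $u_0$ and $\theta_0$, but never on $M$ or $N$. For $\iota=\pm1$, the symbol $g^\iota$ means $g$ if $\iota=1$ and $\bar g$ otherwise. We use the identities
\begin{equation}\label{Herm}
\partial_\zeta H_{j,k}=jH_{j-1,k},\qquad\partial_{\bar\zeta}H_{j,k}=kH_{j,k-1},\qquad\partial_\sigma H_{j,k}=-\partial_\zeta\partial_{\bar\zeta}H_{j,k},
\end{equation}
and the fact that $H_{j,j}$ is real.

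Let $\|\cdot\|_{\mathcal C_T}$ be the norm of $C^{1/4}([0,T];H^{-3})$. The process $\int_0^tS(-s)\,dZ(s)$ is a Wiener process in $H^{-1}$ with the same law as $Z$. Fernique's theorem and Brownian scaling therefore give
\begin{equation}\label{ztail}
\PP(\|z\|_{\mathcal C_T}>\lambda)\le Ce^{-c\lambda^2/T},\qquad T\ge1 .
\end{equation}
By \eqref{mild}, a solution at level $N$ satisfies, for $t\le T$,
\begin{equation}\label{Hol}
\|u\|_{\mathcal C_t}\les\|z\|_{\mathcal C_T}+T\|F_N(\theta,u)\|_{L^2([0,t];H^{-1})}.
\end{equation}

\subsection{The phase function and the Strichartz estimate}

\begin{lemma}\label{LEM:count}
Let $\iota=\pm1$ and $d\in\Z^2$, with $(\iota,d)\ne(1,0)$. Uniformly in $d$, $a\in\Z$ and $L\ge1$,
\[
\sum_{L<|k|\le M}\frac1{\jb k^2\,\big\langle|\iota k+d|^2-\iota|k|^2+a\big\rangle}\les\frac{\log M}L .
\]
\end{lemma}

\begin{proof}
Each level set of $k\mapsto|\iota k+d|^2-\iota|k|^2$ lies on a line or a circle, so it has $O(r)$ lattice points in $\{|k|\le r\}$. The sum of $\jb k^{-2}$ over its points with $|k|>L$ is thus $O(1/L)$. The function takes $O(M^2)$ distinct integer values $j$ on $\{|k|\le M\}$, and the sum of $\jb{j+a}^{-1}$ over these is $O(\log M)$.
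\end{proof}

We also use the estimate of Herr and Kwak \cite{HK}:
\begin{equation}\label{Str}
\|S(t)f\|_{L^4([0,1]\times\T^2)}\les(\log M)^{1/4}\|f\|_{L^2},\qquad f\in E_M .
\end{equation}

\subsection{Probabilistic tools}
We refer to \cite{Ja} for Wick products and Wiener chaos. Let $P_\varrho f(v)=\E f(\varrho v+\sqrt{1-\varrho^2}\,\phi)$ be the Mehler operator. Nelson's theorem \cite{Ne} states that
\begin{equation}\label{Nelson}
\|P_\varrho f\|_{L^{\tilde p}(\mu_1)}\le\|f\|_{L^p(\mu_1)}\qquad\text{if }1<p\le\tilde p,\quad\varrho^2\le\frac{p-1}{\tilde p-1}.
\end{equation}

A \emph{Wick form of degree $k$} is a Borel map $X(\theta,v)$ into a separable Banach space $E$ such that $X(\theta,\theta^{1/2}v)=\theta^{k/2}X(1,v)$ and $X(1,\phi)$ lies in the $k$th homogeneous $E$-valued chaos. We set
\[
[X]=[X]_E=\big(\E\|X(1,\phi)\|_E^2\big)^{1/2}.
\]
We call $X$ \emph{cylindrical} if it is a polynomial in $\theta$, $\Pi_Mv$ and $\overline{\Pi_Mv}$ for some finite $M$.

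\begin{lemma}\label{LEM:tail}
Let $0<\theta\le R_2$. Suppose that a random variable $v$ and an event $G$ satisfy
\[
\PP(G\cap\{v\in B\})\le R_1\,\mu_\theta(\Pi_N^{-1}B)^{\theta/R_2}
\]
for all Borel sets $B$. If $X$ is a Wick form of degree $k$ that depends only on $\theta$ and $\Pi_Nv$, then
\[
\PP\big(G\cap\{\|X(\theta,v)\|>\lambda[X]\}\big)\le C_kR_1\exp\big(-c_k\lambda^{2/k}/R_2\big).
\]
\end{lemma}

\begin{proof}
We have $\varrho^k\|X(1,\cdot)\|=\|P_\varrho X(1,\cdot)\|\le P_\varrho\|X(1,\cdot)\|$. By \eqref{Nelson}, the $L^p$ norm of $\|X(1,\phi)\|$ is at most $(p-1)^{k/2}[X]$ for $p\ge2$. Chebyshev's inequality and scaling give
\[
\mu_\theta\big(\|X(\theta,\cdot)\|>\lambda[X]\big)\le C_k\exp(-c_k\lambda^{2/k}/\theta).
\]
Now raise this to the power $\theta/R_2\le1$.
\end{proof}

In particular, if $u$ is $(T,R)$-controlled on $G$, then for $0<t\le T$ and $p<\infty$,
\begin{equation}\label{mom}
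\big\|\ind_G\|X(\theta(t),u(t))\|\big\|_{L^p(\PP)}\les_{R,p,k}[X].
\end{equation}
For cylindrical $X$, both \eqref{mom} and the tail bound extend to $t=0$ by continuity of paths and Fatou's lemma.

Fix signs $\iota_1,\dots,\iota_q$ and write $\mathbf g_k=\wick{g_{k_1}^{\iota_1}\cdots g_{k_q}^{\iota_q}}$ for $k=(k_1,\dots,k_q)$. For scalar coefficients,
\begin{equation}\label{iso}
\E\Big|\sum_ka(k)\mathbf g_k\Big|^2\le q!\sum_k|a(k)|^2 .
\end{equation}
For matrices we use the following known bound, which goes back to \cite{HP}; see also \cite{BLNH} and the random tensor estimate of \cite{DNY2}. We recall the proof because we need the loss to be logarithmic.

\begin{lemma}\label{LEM:matrix}
Let $a(k,n,n')$ be supported where $|k_j|,|n|,|n'|\le M$. For $J\subset\{1,\dots,q\}$, let $a_J$ be the matrix with entries $a(k,n,n')$, rows indexed by $(n,k_J)$ and columns by $(n',k_{J^c})$. Then
\[
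\Big(\E\Big\|\sum_ka(k,\cdot,\cdot)\mathbf g_k\Big\|_{\rm op}^2\Big)^{1/2}\les_q(\log M)^{q/2}\max_J\|a_J\|_{\rm op}.
\]
\end{lemma}

\begin{proof}
Write $g=q^{-1/2}(g^{(1)}+\dots+g^{(q)})$ with independent copies $g^{(j)}$ of $(g_n)$. Conditional expectation acts on Wick products by projecting each factor, so
\[
\E\Big[\prod_j(g^{(j)}_{k_j})^{\iota_j}\,\Big|\,g\Big]=q^{-q/2}\mathbf g_k .
\]
By Jensen's inequality we may replace $\mathbf g_k$ by this product of independent factors. For $p\ge2$, the noncommutative Khintchine inequality \cite[Section 9.8]{Pi} bounds $(\E\|\sum_ng_nA_n\|_{S_p}^p)^{1/p}$ by $C\sqrt p$ times the larger of the Schatten $S_p$ norms of the block row and the block column formed by the $A_n$. Applying it to $g^{(1)},\dots,g^{(q)}$ in turn gives the bound $C_qp^{q/2}\max_J\|a_J\|_{S_p}$. All dimensions are at most $M^{C_q}$, so for $p=2+\log M$ the $S_p$ norms are comparable to operator norms.
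\end{proof}

\subsection{On the Wick powers}
Let $c_j$ be the $j$-fold convolution of $\jb\cdot^{-2}$ on $\Z^2$. Iterating the bound $\jb\cdot^{-a}*\jb\cdot^{-b}\les\jb\cdot^{2-a-b}$, valid for $a,b<2<a+b$, gives
\begin{equation}\label{conv}
c_j(n)\les_j\jb n^{-1}.
\end{equation}

\begin{lemma}\label{LEM:size}
For $2\le M\le N\le\infty$ with $M$ finite, and $r\in\R$,
\begin{gather}
[F_N-F_M]_{H^{-1}}+[V_N-V_M]\les M^{-1/2},\label{size1}\\
[\Pi_MF_N]_{L^2}\les\ell^m,\qquad[\Pi_M]_{L^2}\les\ell^{1/2},\qquad[S(r)\Pi_M]_{L^\infty}\les\ell.\label{size2}
\end{gather}
\end{lemma}

\begin{proof}
For finite $N$, each term in the Fourier expansions of $F_N-F_M$ and $V_N-V_M$ contains a frequency larger than $M$. By \eqref{iso} and \eqref{conv}, the square of the left side of \eqref{size1} is bounded by $C\sum_{|k|>M}\jb k^{-2}c_{2m-1}(k)\les M^{-1}$. This gives convergence along dyadic $N$, in mean square and almost everywhere, and hence the case $N=\infty$.

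Next, $[F_{M'}]_{L^2}^2\les\sigma_{M'}^{2m-1}$. Taking $M'=\min(M^2,N)$ and using \eqref{size1} for $F_N-F_{M'}$ gives the first bound in \eqref{size2}. The second is immediate. The third follows from Bernstein's inequality $\|f\|_{L^\infty}\les M^{2/p}\|f\|_{L^p}$ on $E_M$ with $p=2+\ell$, since $S(r)\Pi_M\phi(x)$ is Gaussian with variance $\sigma_M$.
\end{proof}

\section{Local stability}\label{SEC:stab}

In this section constants may also depend on $T$ and $R$.

\subsection{The stability result}

\begin{proposition}\label{PROP:stab}
Let $u,u'$ be solutions at levels $N,N'$, both $(T,R)$-controlled on $G$. Let $I\subset[0,T]$ be a closed interval with left endpoint $t_0$. If $M\ge M_0(|I|)$ and $M^4\le\min(N,N')$, then $w=\Pi_M(u'-u)$ satisfies
\[
\PP\Big(G\cap\Big\{\|w(t_0)\|_{L^2}\le M^{-\frac18},\ \sup_I\|w\|_{L^2}>M^{-\frac1{16}}\Big\}\Big)\le C|I|^2+CM^{-\frac1{56}},
\]
where $C$ is independent of $I$.
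\end{proposition}

The square on $|I|$ allows us to sum this estimate over a fine partition of $[0,T]$.

\subsection{Nonlinear estimates}
In the next two lemmas $u$ is a solution at level $N$ that is $(T,R)$-controlled on $G$. We write $Z_{s,t}=z(t)-S(t-s)z(s)$.

\begin{lemma}\label{LEM:sup}
Let $2\le M\le N$ and $M^{-1}\le\tau\le1$. On $G$, outside an event of probability $O(M^{-1})$,
\begin{equation}\label{sup}
\|S(r)\Pi_Mu(t)\|_{L^\infty}\le\ell^2,\qquad\|\Pi_MZ_{s,t}\|_{L^\infty}\le\tau^{1/2}\ell^2
\end{equation}
for all $r\in[0,1]$ and $s,t\in[0,T]$ with $0\le t-s\le\tau$.
\end{lemma}

\begin{proof}
By \eqref{ztail}, \eqref{Hol}, \eqref{mom} and \eqref{size1}, we may assume $\|u\|_{\mathcal C_T}+\|z\|_{\mathcal C_T}\le M$. The functions in \eqref{sup} are then $\frac14$-H\"older in $(r,s,t,x)$ with constant $M^C$. It suffices to prove the bounds, with an extra factor $\frac12$, on a grid of $O(M^C)$ points. At each point the first fails with probability $O(e^{-c\ell^2})$, by Lemma \ref{LEM:tail} and \eqref{size2}. The second fails with probability $O(e^{-c\ell^3})$, since $\Pi_MZ_{s,t}(x)$ is a centered Gaussian of variance at most $\tau\sigma_M$.
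\end{proof}

The projection $\Pi_Mu$ solves the equation at level $M$ up to an error:
\begin{equation}\label{proj}
\Pi_Mu(t)=\Pi_Mz(t)-i\int_0^tS(t-s)\Pi_MF_M(\theta(s),u(s))\,ds-i\rho(t),
\end{equation}
where $\rho(t)=\int_0^tS(t-s)\Pi_M(F_N-F_M)(\theta(s),u(s))\,ds$. The integrand is not small in $L^2$, but the integral is.

\begin{lemma}[Truncation error]\label{LEM:err}
If $M^4\le N$, then $\E\big[\ind_G\sup_{t\le T}\|\rho(t)\|_{L^2}\big]\les M^{-1/7}$.
\end{lemma}

\begin{proof}
Let $M_1=M^4$. By \eqref{size1}, $[\Pi_M(F_N-F_{M_1})]_{L^2}\les M^{-1}$. In view of \eqref{mom}, it remains to treat $D=\Pi_M(F_{M_1}-F_M)$. Divide $[0,T]$ into intervals $[t_j,t_j+h]$ with $h\sim M^{-1/3}$. The incomplete interval ending at $t$ contributes at most $h^{1/2}\|D(\theta,u)\|_{L^2([0,T];L^2)}$, whose expectation on $G$ is $O(h^{1/2}\ell^m)$.

On each complete interval we replace $D(\theta(s),u(s))$ by $D(\theta(t_j),S(s-t_j)u(t_j))$. For $M'\in\{M,M_1\}$, let $v=\Pi_{M'}u(s)$ and $\tilde v=S(s-t_j)\Pi_{M'}u(t_j)$. By \eqref{Herm},
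\[
\|F_{M'}(\theta(s),v)-F_{M'}(\theta(t_j),\tilde v)\|_{L^2}
\les(\|v\|_{L^\infty}+\|\tilde v\|_{L^\infty}+\ell)^{2m}(\|v-\tilde v\|_{L^2}+h).
\]
By \eqref{mild},
\[
\|v-\tilde v\|_{L^2}\le\|\Pi_{M'}Z_{t_j,s}\|_{L^2}+\int_{t_j}^s\|\Pi_{M'}F_N(\theta,u)\|_{L^2}\,dr.
\]
Cauchy--Schwarz, \eqref{mom} and \eqref{size2} show that the total cost of the replacements has expectation $O(h^{1/2}\ell^C)$ on $G$.

What is left is bounded by $\sum_j\|X(\theta(t_j),u(t_j))\|_{L^2}$, for the Wick form
\[
X(\theta,v)=\int_0^hS(-r)D(\theta,S(r)v)\,dr .
\]
With $m$ positive and $m-1$ negative signs, \eqref{iso} gives
\[
[X]_{L^2}^2\les\sum_k\Big\langle|n|^2-\sum_j\iota_j|k_j|^2\Big\rangle^{-2}\prod_{j=1}^{2m-1}\jb{k_j}^{-2},\qquad n=\sum_j\iota_jk_j,
\]
where $|n|\le M<\max_j|k_j|\le M_1$. Choose $j$ with $|k_j|>M$ and fix the other frequencies, so that $n=\iota_jk_j+d$. Since $n\ne k_j$, we have $(\iota_j,d)\ne(1,0)$. Lemma \ref{LEM:count} yields $[X]_{L^2}^2\les\ell^{2m-1}M^{-1}$. The expectation in the statement is therefore at most
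\[
C\ell^C\big(h^{1/2}+h^{-1}M^{-1/2}\big)\les M^{-1/7}.\qedhere
\]
\end{proof}

We now estimate the averaged potential. For $f,f'\in E_M$, define
\[
\mathcal B(\theta,v)(f,f')=\int_0^\tau\!\!\int_{\T^2}H_{m,m-2}\big(S(r)\Pi_Mv;\theta\sigma_M\big)\,\overline{S(r)f}\;\overline{S(r)f'}\,dx\,dr .
\]
This is a cylindrical Wick form of degree $q=2m-2$, and we give it the operator norm on $L^2\times L^2$.

\begin{lemma}[Random bilinear estimate]\label{LEM:bil}
Let $M$ be large and
\begin{equation}\label{tau}
\tfrac12\exp(-\ell^{1/2m})\le\tau\le\exp(-\ell^{1/2m}).
\end{equation}
Then $[\mathcal B]\les\tau\ell$.
\end{lemma}

\begin{proof}
Take $\iota_j=1$ for $j\le m$ and $\iota_j=-1$ for $m<j\le q$. In the Fourier basis, $\mathcal B(1,\phi)$ has matrix $\sum_ka(k,n,n')\mathbf g_k$, where all frequencies are at most $M$ and
\[
a(k,n,n')=\ind_{\{\sum\iota_jk_j=n+n'\}}\,\omega\prod_{j=1}^q\jb{k_j}^{-1},\qquad\omega=\int_0^\tau e^{ir\Omega}\,dr .
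\]
Here $\Omega=|n|^2+|n'|^2-\sum_j\iota_j|k_j|^2$, and $|\omega|\les\min(\tau,\jb\Omega^{-1})$. Let $L=\tau^{-4}$. Then $L\le M$ and $(\log L)^q\les\ell$, and $\tau\ell^C\les_C1$ for every $C$. Call an index $j$ \emph{paired} if $\iota_j=1$ and $k_j\in\{n,n'\}$. We split the coefficients $a$ into three groups.

\smallskip\noindent
\textbf{Case 1:} $\max_j|k_j|\le L$.

These terms form $\mathcal B$ with the potential $H_{m,m-2}(S(r)\Pi_L\phi;\sigma_L)$. Their norm is at most
\[
C\int_0^\tau\big(\|S(r)\Pi_L\phi\|_{L^\infty}+\sigma_L^{1/2}\big)^q\,dr .
\]
By \eqref{size2} and hypercontractivity, its $L^2(\PP)$ norm is $O(\tau(\log L)^q)=O(\tau\ell)$.

\smallskip\noindent
\textbf{Case 2:} $\max_j|k_j|>L$, and some index is paired.

We use the Hilbert--Schmidt norm. By \eqref{iso} and symmetry, it suffices to sum $|a|^2$ over all terms with $k_1=n$. Then $\Omega$ and $n'=\sum_{j\ge2}\iota_jk_j$ do not involve $k_1$, and the sum is at most
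\[
\sigma_M\sum_{k_2,\dots,k_q}|\omega|^2\prod_{j\ge2}\jb{k_j}^{-2}.
\]
We claim that the last sum is $O(\tau^2\ell)$. If $k_j=n'$ for some $j\ge2$ with $\iota_j=1$, the other $q-2$ frequencies have signed sum zero, and \eqref{conv} bounds the contribution by $C\tau^2\sigma_M$. The terms with $\max_{j\ge2}|k_j|\le L$ contribute at most $\tau^2\sigma_L^{q-1}\les\tau^2\ell$. In each remaining term, some $j\ge2$ has $|k_j|>L$, and $n'=\iota_jk_j+d$ with $(\iota_j,d)\ne(1,0)$. Summing first in $k_j$ by Lemma \ref{LEM:count}, we bound these by $C\ell^{q-1}/L\les\tau^2$. This proves the claim, so Case 2 contributes $O(\tau\ell)$.

\smallskip\noindent
\textbf{Case 3:} $\max_j|k_j|>L$, and no index is paired.

We apply Lemma \ref{LEM:matrix}. Fix $J$. For unit vectors $x(n,k_J)$ and $x'(n',k_{J^c})$, we bound $\sum|a||x||x'|$ over the terms with $|k_i|>L$, for each fixed $i$. By Cauchy--Schwarz, this is at most $(\Sigma_1\Sigma_2)^{1/2}$, where
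\[
\Sigma_1=\sup_{n,k_J}\sum_{n',k_{J^c}}|\omega|\prod_{j\notin J}\jb{k_j}^{-2},\qquad
\Sigma_2=\sup_{n',k_{J^c}}\sum_{n,k_J}|\omega|\prod_{j\in J}\jb{k_j}^{-2},
\]
and the sums run over the terms under consideration. The convolution constraint determines $n'$ in $\Sigma_1$ and $n$ in $\Sigma_2$, so both are $O(\ell^q)$. If $i\notin J$, we sum first over $k_i$ in $\Sigma_1$. As $i$ is not paired, Lemma \ref{LEM:count} applies and gives $\Sigma_1\les\ell^q/L$. If $i\in J$, the same holds for $\Sigma_2$. Thus the matrices in Lemma \ref{LEM:matrix} have norm $O(\ell^q\tau^2)$, and Case 3 contributes $O(\ell^{3q/2}\tau^2)=O(\tau)$.
\end{proof}

\subsection{Proof of Proposition \ref{PROP:stab}}
For $M\ge M_0(|I|)$ we can divide $I$ into intervals $I_j=[t_j,t_j+\tau]$ with $\tau$ as in \eqref{tau}. As $M\to\infty$, $\tau$ is smaller than every negative power of $\ell$ and larger than every negative power of $M$.

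By Lemmas \ref{LEM:sup} and \ref{LEM:err}, after removing from $G$ an event of probability $O(M^{-1/56})$, we may assume that \eqref{sup} holds for $u$ and $u'$, and that their errors satisfy $\|\rho\|_{L^2},\|\rho'\|_{L^2}\le M^{-1/8}$ on $[0,T]$. Let $U=\Pi_Mu$ and $y=w+i(\rho'-\rho)$. By \eqref{proj},
\begin{equation}\label{yeq}
i\partial_ty=\Lambda y+\Pi_M\mathcal D,\qquad\mathcal D=F_M(\theta,U+w)-F_M(\theta,U),
\end{equation}
and $\|y-w\|_{L^2}\le2M^{-1/8}$. By \eqref{Herm} and \eqref{sup}, we have $|\mathcal D|\les\ell^C|w|$ and
\[
\mathcal D=mH_{m-1,m-1}(U;\theta\sigma_M)\,w+(m-1)W\bar w+O(\ell^C|w|^2),\qquad W=H_{m,m-2}(U;\theta\sigma_M).
\]
Distinguishing whether $|w|\le2|y|$, we see that $|w|^2\les|y|^2+\ell^2|w-y|$. Since $H_{m-1,m-1}$ is real,
\begin{equation}\label{dy}
\frac d{dt}\|y\|_{L^2}^2=2(m-1)\im\int W\bar y^2\,dx+O\Big(\ell^CM^{-\frac18}\|y\|_{L^2}+\ell^C\|y\|_{L^3}^3\Big).
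\end{equation}

Set $\eta_j^2=\|y(t_j)\|_{L^2}^2+M^{-2/9}$, and suppose that $\eta_j\le M^{-1/16}$. Let $y_j(t)=S(t-t_j)y(t_j)$. Gronwall's inequality and Duhamel's formula for \eqref{yeq}, with \eqref{Str} and Minkowski's inequality, give
\begin{equation}\label{short}
\begin{gathered}
\sup_{I_j}\|y\|_{L^2}\le2\eta_j,\qquad\sup_{I_j}\|y-y_j\|_{L^2}\les\tau\ell^C\eta_j,\\
\|y\|_{L^4(I_j\times\T^2)}+\|y_j\|_{L^4(I_j\times\T^2)}\les\ell\,\eta_j .
\end{gathered}
\end{equation}
The integral over $I_j$ of the error in \eqref{dy} is thus at most
\[
C\ell^C\big(\tau M^{-1/8}\eta_j+\tau^{1/2}\eta_j^3\big)\les\tau\eta_j^2 .
\]
Replacing $y$ by $y_j$ in the main term costs $O(\tau^2\ell^C\eta_j^2)$.

We next replace $W$ by $W_j(t)=H_{m,m-2}(S(t-t_j)U(t_j);\theta(t_j)\sigma_M)$. By \eqref{proj},
\[
U(t)-S(t-t_j)U(t_j)=\Pi_MZ_{t_j,t}+e(t),\qquad\sup_{I_j}\|e\|_{L^2}\les\tau\ell^C+M^{-1/8}\les\tau\ell^C .
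\]
Hence $|W-W_j|\les\ell^C(\tau^{1/2}+|e|)$ by \eqref{sup}. Using \eqref{short},
\[
\int_{I_j}\!\int|W-W_j||y_j|^2\les\ell^C\Big(\tau^{3/2}\eta_j^2+\|e\|_{L^2(I_j\times\T^2)}\|y_j\|_{L^4(I_j\times\T^2)}^2\Big)\les\tau^{3/2}\ell^C\eta_j^2 .
\]
Finally, $\int_{I_j}\int W_j\bar y_j^2=\mathcal B(\theta(t_j),u(t_j))(y(t_j),y(t_j))$. With $Y_j=1+(\tau\ell)^{-1}\|\mathcal B(\theta(t_j),u(t_j))\|$, we have shown that
\begin{equation}\label{step}
\eta_{j+1}^2\le(1+C_1\tau\ell\,Y_j)\,\eta_j^2\qquad\text{whenever }\eta_j\le M^{-1/16}.
\end{equation}

Lemma \ref{LEM:bil} and \eqref{mom} give $\E[\ind_GY_j^2]\les1$. Therefore $\E[\ind_G(\tau\sum_jY_j)^2]\les|I|^2$. After removing a further event of probability $O(|I|^2)$, we have $C_1\tau\sum_jY_j\le\frac1{18}$. If $\|w(t_0)\|_{L^2}\le M^{-1/8}$, then $\eta_0^2\le2M^{-2/9}$, and induction with \eqref{step} gives
\[
\eta_j^2\le2M^{-\frac29+\frac1{18}}=2M^{-\frac16}
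\]
for all $j$. By \eqref{short}, $\sup_I\|w\|_{L^2}\les M^{-1/12}$. This is below $M^{-1/16}$ for large $M$. \qed

\section{Uniform bounds on the transported measure}\label{SEC:apriori}

In this section $N$ is finite, and constants do not depend on $T$.

\subsection{A weighted inequality for the law}
For fixed $\theta$, the equation $i\partial_tv=\Lambda v+\Pi_NF_N(\theta,v)$ on $E_N$ has Hamiltonian $\|v\|_{H^1}^2+V_N(\theta,v)$. Its flow is global, by conservation of mass, and preserves Lebesgue measure. Along it,
\begin{equation}\label{Qdef}
\frac d{dt}\|v\|_{H^1}^2=-\frac d{dt}V_N(\theta,v)=Q(\theta,v):=2\im\jb{F_N(\theta,v),\Lambda v}.
\end{equation}
We abbreviate $Q(t)=Q(\theta(t),u_N(t))$, and likewise $F_N(t)$ and $V_N(t)$.

\begin{lemma}\label{LEM:hyp}
Let $K>0$ and $b(t)=(K+\theta(t))^{-1}$. For $t>0$ and Borel $\psi:E_N\to[0,\infty)$,
\begin{equation}\label{hyp}
\E\Big[\psi(u_N(t))\,e^{-\int_0^tbQ\,ds}\Big]\le e^{\|u_0\|_{H^1}^2/K}\Big(\int\psi(\Pi_Nv)^{\frac1{b(t)\theta(t)}}\,d\mu_{\theta(t)}(v)\Big)^{b(t)\theta(t)}.
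\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma_\theta=(\Pi_N)_\#\mu_\theta$. Its Lebesgue density on $E_N$ is proportional to $\exp(-\|v\|_{H^1}^2/\theta)$. For a measure $\nu=f\gamma_\theta$, define
\[
\|\nu\|_\theta=\|f\|_{L^p(\gamma_\theta)},\qquad p=1+\theta/K .
\]
The dual exponent is $(K+\theta)/\theta$. This norm has three properties.

(a) \emph{Shifts.} The law of $\Pi_N(u_0+\theta^{1/2}\phi)$ has density
\[
f(v)=\exp\big(\theta^{-1}(2\re\jb{v,\Lambda\Pi_Nu_0}-\|\Pi_Nu_0\|_{H^1}^2)\big).
\]
A Gaussian integral shows that its norm is
\[
\exp\big((p-1)\|\Pi_Nu_0\|_{H^1}^2/\theta\big)\le\exp(\|u_0\|_{H^1}^2/K).
\]

(b) \emph{Noise.} We have $\|\nu*\gamma_h\|_{\theta+h}\le\|\nu\|_\theta$. Indeed, if $x\sim\gamma_\theta$ and $x'\sim\gamma_h$ are independent, the density of $\nu*\gamma_h$ with respect to $\gamma_{\theta+h}$ is $\E[f(x)\,|\,x+x']$. After rescaling both variables to have law $\gamma_1$, this is the Mehler operator with $\varrho^2=\theta/(\theta+h)$. Thus \eqref{Nelson} applies, with equality in its condition on $\varrho$.

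(c) \emph{Transport.} Let $\Phi$ be a volume preserving diffeomorphism of $E_N$, and put $D(v)=\|\Phi(v)\|_{H^1}^2-\|v\|_{H^1}^2$. Then
\[
\big\|\Phi_\#\big(e^{-D/(K+\theta)}\nu\big)\big\|_\theta=\|\nu\|_\theta .
\]
To see this, write $\|\nu\|_\theta^p=\int\nu^p\gamma_\theta^{1-p}\,dv$ in terms of Lebesgue densities and change variables. The integrand is multiplied by $\exp(-\frac{pD}{K+\theta}+\frac{(p-1)D}\theta)=1$.

Now let $h=t/n$ and $t_j=jh$. Define $v^h$, starting from $u_N(0)$, as follows. On $(t_j,t_{j+1}]$, first add $\Pi_N(Z(t_{j+1})-Z(t_j))$, and then follow the Hamiltonian flow with $\theta$ frozen at $\theta(t_{j+1})$. Write $s^+=t_{j+1}$ for $s\in(t_j,t_{j+1}]$. We apply (a) after the first addition of noise, and then (c) and (b) alternately, using the independence of the increments. By \eqref{Qdef} and H\"older's inequality,
\[
\E\Big[\psi(v^h(t))\exp\Big(-\int_0^tb(s^+)\,Q(\theta(s^+),v^h(s))\,ds\Big)\Big]
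\]
is bounded by the right side of \eqref{hyp}.

The path $v^h$ solves the same integral equation as $u_N$, with $Z(s)$ and $\theta(s)$ replaced by $Z(s^+)$ and $\theta(s^+)$. The vector field is locally Lipschitz, so Gronwall's inequality shows that $v^h\to u_N$ uniformly on $[0,t]$, almost surely. Fatou's lemma gives \eqref{hyp} for lower semicontinuous $\psi$. The general case follows by approximating $\psi$ from above by such functions in $L^{1/(b\theta)}(\gamma_{\theta(t)})$.
\end{proof}

Property (a) also controls the initial data. Apply it with $K=1$ and $\theta_0<\theta\le\theta_0+1$, use H\"older's inequality and Lemma \ref{LEM:tail}, and let $\theta\downarrow\theta_0$. For every cylindrical Wick form $X$ of degree $k$ on $E_N$, we obtain
\begin{equation}\label{tail0}
\PP\big(\|X(\theta_0,u_N(0))\|>\lambda[X]\big)\le Ce^{-c\lambda^{2/k}}.
\end{equation}

\subsection{Energy estimates and removal of the weight}
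In It\^o's formula for $V_N(t)$, the second order term equals $\frac{\sigma_N}m\int\partial_\zeta\partial_{\bar\zeta}H_{m,m}\,dx\,dt$. By \eqref{Herm}, it cancels the derivative in $\theta$. Hence
\begin{equation}\label{Ito}
dV_N=-Q\,dt+2\re\jb{F_N,\Pi_N\,dZ}.
\end{equation}
Since $b'=-b^2$, it follows that
\begin{equation}\label{weight}
-\int_0^tbQ\,ds=b(t)V_N(t)-b(0)V_N(0)+\int_0^tb^2V_N\,ds-\mathcal M_t,
\end{equation}
where $\mathcal M$ is a martingale with quadratic variation $2\int_0^tb^2\|\Pi_NF_N\|_{H^{-1}}^2\,ds$.

\begin{proposition}\label{PROP:apriori}
There are $A=A(m)$ and $c,K_0>0$ with the following property. For $T\ge1$, $K\ge K_0T^A$ and $2\le N<\infty$, there is an event $G_N$ with $\PP(G_N)\ge1-e^{-K^c}$ on which $u_N$ is $(T,e^K)$-controlled. Moreover, on $G_N$,
\begin{equation}\label{Gbounds}
V_N(t)\ge-K,\qquad\|\Pi_Mu_N(t)\|_{L^2}\le K\log M
\end{equation}
for all $t\le T$ and all dyadic $M\ge2$.
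\end{proposition}

\begin{proof}
Let $\delta=\frac1{2m}$. We choose $A$ and $K_0$ large, so that $T$ and $\theta(T)$ are bounded by a small power of $K$. Define
\[
t_*=T\wedge\inf\{t\ge0:\|F_N(t)\|_{H^{-1}}\ge K\ \text{or}\ V_N(t)\le-K\}
\]
and
\[
\Omega_0=\Big\{V_N(0)\le K,\quad\|z\|_{\mathcal C_T}\le K,\quad\sup_{t\le t_*}\mathcal M_t\le K^\delta\Big\}.
\]
Since $b\le1/K$, the quadratic variation of $\mathcal M$ up to $t_*$ is at most $2T$. The exponential martingale inequality, \eqref{tail0} and \eqref{ztail} give
\[
\PP(\Omega_0^c)\les e^{-K^{2\delta}/4T}+e^{-cK^{1/m}}+e^{-cK^2/T}.
\]

\smallskip\noindent
\textbf{Step 1: Bounds at a fixed time.}
Let $\Omega_t=\Omega_0\cap\{t\le t_*\}$. For $t>0$, \eqref{weight} shows that on $\Omega_t$
\[
-\int_0^tbQ\,ds\ge b(t)V_N(t)-1-T/K-K^\delta\ge b(t)V_N(t)-2K^\delta .
\]
As $b\ge\frac1{2K}$, Lemma \ref{LEM:hyp} with $\psi=\ind_B$ yields
\[
\E\big[\ind_{\Omega_t}e^{b(t)V_N(t)}\ind_B(u_N(t))\big]\le e^{3K^\delta}\mu_{\theta(t)}(\Pi_N^{-1}B)^{\theta(t)/2K}.
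\]
We use this in two ways. Since $bV_N\ge-1$ on $\Omega_t$,
\begin{equation}\label{fix1}
\PP\big(\Omega_t\cap\{u_N(t)\in B\}\big)\le e^{4K^\delta}\mu_{\theta(t)}(\Pi_N^{-1}B)^{\theta(t)/2K}.
\end{equation}
Taking $B=E_N$ instead,
\begin{equation}\label{fix2}
\PP\big(\Omega_t\cap\{V_N(t)>8K^{1+\delta}\}\big)\le e^{-K^\delta}.
\end{equation}
By \eqref{fix1} and Lemma \ref{LEM:tail}, a cylindrical Wick form of degree $k$ on $E_N$ satisfies
\begin{equation}\label{fix3}
\PP\big(\Omega_t\cap\{\|X(\theta(t),u_N(t))\|>\lambda[X]\}\big)\les\exp\big(4K^\delta-c\lambda^{2/k}/K\big).
\end{equation}
At $t=0$, \eqref{fix2} is trivial and \eqref{fix3} follows from \eqref{tail0}.

\smallskip\noindent
\textbf{Step 2: Bounds up to the stopping time.}
Let $L\in[K^{16m},2K^{16m})$ be dyadic, and put $L'=L\wedge N$. For dyadic $M\ge2$, set
\[
D_M(t)=\|F_{2M\wedge N}-F_{M\wedge N}\|_{H^{-1}}+|V_{2M\wedge N}-V_{M\wedge N}|,
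\]
evaluated at $(\theta(t),u_N(t))$. On $\Omega_0$, \eqref{Hol} gives $\|u_N\|_{\mathcal C_{t_*}}\les K^2$. The quantities $D_M$, $V_{M\wedge N}$ and $\|\Pi_Mu_N\|_{L^2}$ involve only frequencies up to $2M$. They are therefore $\frac14$-H\"older on $[0,t_*]$ with constant $(KM)^C$. Choose $A_1=A_1(m)$ so that they vary by at most $(KM)^{-1}$ over times of length $(KM)^{-A_1}$, and let
\[
\Gamma_M=(KM)^{-A_1}\Z\cap[0,T].
\]

Let $G_N$ be the part of $\Omega_0$ on which the following hold at all the indicated times $t\le t_*$:
\begin{align*}
\|\Pi_Mu_N(t)\|_{L^2}&\le\tfrac12K\log M&&(M\ge2,\ t\in\Gamma_M),\\
D_M(t)&\le M^{-1/4}&&(M\ge L,\ t\in\Gamma_M),\\
V_N(t)&\le8K^{1+\delta}&&(t\in\Gamma_L).
\end{align*}
By Lemma \ref{LEM:size}, \eqref{fix2} and \eqref{fix3},
\[
\PP(\Omega_0\setminus G_N)\les e^{4K^\delta}\sum_{M\ge2}|\Gamma_M|\Big(e^{-cK\log M}+\ind_{M\ge L}\,e^{-cM^{1/4m}/K}\Big)+|\Gamma_L|e^{-K^\delta}.
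\]
For $M\ge L$ we have $M^{1/4m}/K\ge KM^{1/8m}$. Hence $\PP(G_N^c)\le e^{-K^c}$ for some $c>0$.

On $G_N$, compare each $t\le t_*$ with the nearest grid point to its left. This gives the second bound in \eqref{Gbounds} up to $t_*$, as well as $D_M(t)\le2M^{-1/4}$ for $M\ge L$. Summing over $M$,
\begin{equation}\label{high}
\|F_N(t)-F_{L'}(t)\|_{H^{-1}}+|V_N(t)-V_{L'}(t)|\le1,\qquad t\le t_* .
\end{equation}
Thus $V_{L'}\le8K^{1+\delta}+1$ on $\Gamma_L\cap[0,t_*]$, and so $V_{L'}\le9K^{1+\delta}$ on all of $[0,t_*]$.

\smallskip\noindent
\textbf{Step 3: The stopping time equals $T$.}
Young's inequality gives the pointwise bounds
\[
H_{m,m}(\zeta;\sigma)\ge\tfrac12|\zeta|^{2m}-C\sigma^m,\qquad|H_{m,m-1}(\zeta;\sigma)|^{\frac1{1-\delta}}\les|\zeta|^{2m}+\sigma^m .
\]
We apply them with $\sigma=\theta(t)\sigma_{L'}\les T\log K$, for which $\sigma^m\le K^{1/2}$. Using \eqref{high} and the embedding $L^{1/(1-\delta)}(\T^2)\subset H^{-1}(\T^2)$, we find on $G_N$, for $t\le t_*$,
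\[
V_N(t)\ge-CK^{1/2},\qquad\|F_N(t)\|_{H^{-1}}\les K^{(1+\delta)(1-\delta)}=K^{1-\delta^2}.
\]
For large $K$ neither threshold in the definition of $t_*$ is attained at time $t_*$. By continuity, $t_*=T$ on $G_N$. This proves \eqref{Gbounds}. It also gives $G_N\subset\Omega_t$ for all $t\le T$, so \eqref{fix1} implies \eqref{control} with $R=e^K$.
\end{proof}

\section{Convergence of the truncated dynamics and uniqueness}\label{SEC:conv}

We first iterate the local stability estimate.

\begin{lemma}\label{LEM:iter}
Given $T,R,M_*$ and $\eta>0$, there is $N_0$ such that any two solutions $u,u'$ at levels at least $N_0$, both $(T,R)$-controlled on $G$, satisfy
\[
\PP\Big(G\cap\Big\{\sup_{t\le T}\|\Pi_{M_*}(u-u')(t)\|_{L^2}>\eta\Big\}\Big)\le\eta .
\]
\end{lemma}

\begin{proof}
Divide $[0,T]$ into $n$ equal intervals, and let $M_j=M^{2^{-j}}$ for $0\le j\le n$. Apply Proposition \ref{PROP:stab} on the successive intervals with $M_0,M_1,\dots,M_{n-1}$ as frequency scales. The projected difference vanishes at time zero. The conclusion on one interval gives the hypothesis on the next, because $M_j^{-1/16}=M_{j+1}^{-1/8}$ and $\|\Pi_{M_{j+1}}f\|_{L^2}\le\|\Pi_{M_j}f\|_{L^2}$. If $M_n\ge M_*$ is large enough and $N_0=M^4$, we obtain
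\[
\sup_{t\le T}\|\Pi_{M_*}(u-u')\|_{L^2}\le M_n^{-1/8}
\]
on $G$, outside an event of probability at most $CT^2/n+CnM_n^{-1/56}$. Choose first $n$ and then $M$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:main}]
Fix $T\ge1$ and $K\ge K_0T^A$. Let $G_N$ be as in Proposition \ref{PROP:apriori}, and put $R=e^K$. By \eqref{Gbounds},
\begin{equation}\label{Heps}
\sup_{t\le T}\|u_N(t)\|_{H^{-\eps}}\le C_\eps K\quad\text{on }G_N,\qquad\eps>0 .
\end{equation}

\smallskip\noindent
\emph{Convergence.}
On $G_N\cap G_{N'}$, \eqref{Heps} shows that the frequencies above $M_*$ contribute $O(KM_*^{-\eps/2})$ to $\|u_N-u_{N'}\|_{H^{-\eps}}$. Lemma \ref{LEM:iter} handles the others. Hence, for every $\eta>0$,
\[
\limsup_{N,N'\to\infty}\PP\Big(\sup_{t\le T}\|u_N-u_{N'}\|_{H^{-\eps}}>\eta\Big)\le2e^{-K^c}.
\]
As $K$ is arbitrary, $(u_N)$ is Cauchy in probability. Its limit $u$ is adapted, and (i) follows.

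\smallskip\noindent
\emph{Regularity of the limit.}
Along a subsequence, $\ind_{G_N}$ converges weakly in $L^2(\PP)$ to some $\chi$ with $0\le\chi\le1$ and $\E\chi\ge1-e^{-K^c}$. The event $G=\{\chi\ge\frac12\}$ has probability at least $1-2e^{-K^c}$. Let $0<t\le T$, let $O\subset H^{-1}$ be open, and let $0\le\psi\le1$ be continuous with support in $O$. Since $(\Pi_N)_\#\mu_\theta\to\mu_\theta$ weakly, \eqref{control} for the closed set $\operatorname{supp}\psi$ gives
\[
\E[\chi\,\psi(u(t))]=\lim\E[\ind_{G_N}\psi(u_N(t))]\le R\,\mu_{\theta(t)}(O)^{\theta(t)/R}.
\]
Let $\psi\uparrow\ind_O$ and use outer regularity. We conclude that $u$ satisfies \eqref{control} on $G$, with $N=\infty$ and $2R$ in place of $R$.

\smallskip\noindent
\emph{The equation and uniqueness.}
By Lemma \ref{LEM:tail} and \eqref{size1}, for $M\le N$,
\[
\E\big[\ind_{G_N}\|(F_N-F_M)(\theta,u_N)\|_{L^1_TH^{-1}}\big]+\E\big[\ind_G\|(F_\infty-F_M)(\theta,u)\|_{L^1_TH^{-1}}\big]\les_{T,K}M^{-1/2}.
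\]
For fixed $M$, the map $F_M$ is continuous. It follows that $F_N(\theta,u_N)\to F_\infty(\theta,u)$ in probability in $L^1([0,T];H^{-1})$, and we may pass to the limit in \eqref{mild}. Thus $u$ is a regular solution.

If $u'$ is another one, then $u$ and $u'$ are controlled, with a common constant, on an event of probability arbitrarily close to $1$. Lemma \ref{LEM:iter} applies to them for all $M_*$ and $\eta$, so $u=u'$ on $[0,T]$ almost surely. This proves (ii).

\smallskip\noindent
\emph{The free energy inequality.}
Fix $t>0$, write $\theta=\theta(t)$, and let $f:H^{-1}\to\R$ be bounded and continuous. Apply \eqref{hyp} to $\psi=e^{b(t)f}$ and use Jensen's inequality on the left:
\[
b(t)\,\E f(u_N(t))-\E\int_0^tbQ\,ds\le\frac{\|u_0\|_{H^1}^2}K+b(t)\,\theta\log\int e^{f(\Pi_Nv)/\theta}\,d\mu_\theta .
\]
Multiply by $K$ and let $K\to\infty$ with $N$ fixed. By \eqref{Ito}, $\E\int_0^tQ\,ds=\E V_N(0)-\E V_N(t)$. The generating function of the $H_{j,k}$ gives $\E V_N(0)=\frac1m\|\Pi_Nu_0\|_{L^{2m}}^{2m}$. Therefore
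\[
\E f(u_N(t))-\theta\log\int e^{f(\Pi_Nv)/\theta}\,d\mu_\theta+\E V_N(t)\le\|u_0\|_{H^1}^2+\frac1m\|\Pi_Nu_0\|_{L^{2m}}^{2m}.
\]
As for $F_N$, we have $V_N(t)\to V_\infty(\theta,u(t))$ in probability. By \eqref{Gbounds}, $\PP(V_N(t)<-K)\le e^{-K^c}$ for all large $K$, so the negative parts of $V_N(t)$ are uniformly integrable. We let $N\to\infty$ using Fatou's lemma. Taking the supremum over $f$ gives \eqref{free}, by the Donsker--Varadhan formula. Since the entropy is nonnegative and $\E V_\infty(\theta,u(t))>-\infty$, both terms are finite. In particular $\Law(u(t))\ll\mu_\theta$, which proves (iii).

\smallskip\noindent
\emph{Growth.}
Letting $N\to\infty$ in \eqref{Heps} with $K=K_0T^A$, we get
\[
\PP\Big(\sup_{t\le T}\|u(t)\|_{H^{-\eps}}>C_\eps K_0T^A\Big)\le\exp\big(-(K_0T^A)^c\big).
\]
The Borel--Cantelli lemma along integer $T$ gives (iv).
\end{proof}

\begin{thebibliography}{99}

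\bibitem{BLNH} A.~S.~Bandeira, K.~Lucca, P.~Nizi\'c-Nikolac, R.~van Handel, \emph{Matrix chaos inequalities and chaos of combinatorial type}, Proceedings of STOC 2025.

\bibitem{Bo94} J.~Bourgain, \emph{Periodic nonlinear Schr\"odinger equation and invariant measures}, Comm. Math. Phys. 166 (1994).

\bibitem{Bo96} J.~Bourgain, \emph{Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation}, Comm. Math. Phys. 176 (1996).

\bibitem{Bo00} J.~Bourgain, \emph{Invariant measures for NLS in infinite volume}, Comm. Math. Phys. 210 (2000).

\bibitem{BS} B.~Bringmann, G.~Staffilani, \emph{Invariant Gibbs measures for the one-dimensional quintic nonlinear Schr\"odinger equation in infinite volume}, arXiv preprint (2025).

\bibitem{CLO} K.~Cheung, G.~Li, T.~Oh, \emph{Almost conservation laws for stochastic nonlinear Schr\"odinger equations}, J. Evol. Equ. 21 (2021).

\bibitem{CM} K.~Cheung, R.~Mosincat, \emph{Stochastic nonlinear Schr\"odinger equations on tori}, Stoch. Partial Differ. Equ. Anal. Comput. 7 (2019).

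\bibitem{dBD} A.~de Bouard, A.~Debussche, \emph{The stochastic nonlinear Schr\"odinger equation in $H^1$}, Stochastic Anal. Appl. 21 (2003).

\bibitem{DT} A.~Debussche, Y.~Tsutsumi, \emph{Quasi-invariance of Gaussian measures transported by the cubic NLS with third-order dispersion on $\T$}, J. Funct. Anal. 281 (2021).

\bibitem{DNY1} Y.~Deng, A.~Nahmod, H.~Yue, \emph{Invariant Gibbs measures and global strong solutions for nonlinear Schr\"odinger equations in dimension two}, Ann. of Math. 200 (2024).

\bibitem{DNY2} Y.~Deng, A.~Nahmod, H.~Yue, \emph{Random tensors, propagation of randomness, and nonlinear dispersive equations}, Invent. Math. 228 (2022).

\bibitem{FOW} J.~Forlano, T.~Oh, Y.~Wang, \emph{Stochastic nonlinear Schr\"odinger equation with almost space-time white noise}, J. Aust. Math. Soc. 109 (2020).

\bibitem{FT} J.~Forlano, L.~Tolomeo, \emph{Quasi-invariance of Gaussian measures of negative regularity for fractional nonlinear Schr\"odinger equations}, arXiv preprint (2022).

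\bibitem{GKO} M.~Gubinelli, H.~Koch, T.~Oh, \emph{Renormalization of the two-dimensional stochastic nonlinear wave equations}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem{GKOT} M.~Gubinelli, H.~Koch, T.~Oh, L.~Tolomeo, \emph{Global dynamics for the two-dimensional stochastic nonlinear wave equations}, Int. Math. Res. Not. (2022).

\bibitem{HP} U.~Haagerup, G.~Pisier, \emph{Bounded linear operators between $C^*$-algebras}, Duke Math. J. 71 (1993).

\bibitem{HK} S.~Herr, B.~Kwak, \emph{Strichartz estimates and global well-posedness of the cubic NLS on $\T^2$}, Forum Math. Pi 12 (2024).

\bibitem{Ja} S.~Janson, \emph{Gaussian Hilbert spaces}, Cambridge University Press, 1997.

\bibitem{Ne} E.~Nelson, \emph{The free Markoff field}, J. Funct. Anal. 12 (1973).

\bibitem{OQS} T.~Oh, J.~Quastel, P.~Sosoe, \emph{Global dynamics for the stochastic KdV equation with white noise as initial data}, Trans. Amer. Math. Soc. Ser. B 11 (2024).

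\bibitem{OT} T.~Oh, L.~Thomann, \emph{A pedestrian approach to the invariant Gibbs measures for the 2-d defocusing nonlinear Schr\"odinger equations}, Stoch. Partial Differ. Equ. Anal. Comput. 6 (2018).

\bibitem{Pi} G.~Pisier, \emph{Introduction to operator space theory}, Cambridge University Press, 2003.

\bibitem{Tz} N.~Tzvetkov, \emph{Quasiinvariant Gaussian measures for one-dimensional Hamiltonian partial differential equations}, Forum Math. Sigma 3 (2015).

\bibitem{Yu} V.~I.~Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).

\end{thebibliography}

\end{document}
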